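\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\gh}{\mathfrak h}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bb}{\mathbf b}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\spec}{\operatorname{spec}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{hypo}[prop]{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\title{Quantum Friction at Arbitrary Coupling\\ for a Particle in a Homogeneous Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quantized Bruneau--De Bi\`evre model of friction at zero temperature, for every nonzero coupling constant and without infrared regularization. We prove that the displacement of the particle is $O(t^{1-\gamma})$, with an explicit $\gamma>0$. If the medium absorbs at all frequencies, then all the energy above the ground state energy is radiated away, the mean velocity tends to zero, and the Hamiltonian at any nonzero total momentum has purely absolutely continuous spectrum. The proofs use the generator of translations in the boson energy as a conjugate operator.
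\end{abstract}

\section{Introduction}

This paper treats a mathematical model for the slowing down of a quantum particle by the medium through which it moves. The particle lives in $\R^d$. Each point of $\R^d$ carries its own wave field, which the particle can excite and which propagates in three further directions. The classical model is due to Bruneau and De Bi\`evre \cite{BDB}, who showed that it produces linear friction when the waves are fast enough. It is a translation invariant relative of the Caldeira--Leggett model \cite{CL}. Other Hamiltonian mechanisms of friction are studied in \cite{DFP,FG}.

The quantized model was considered in \cite{Br} for a confined particle. For a free particle, De Bi\`evre, Faupin and Schubnel \cite{DFS} proved that the Hamiltonian at nonzero total momentum has absolutely continuous spectrum, at small coupling and under an infrared condition. Duerinckx and Shirley \cite{DS} improved on this with a new conjugate operator and studied the metastability of the bare mass shell, again at small coupling. These results describe the instability of a moving particle, but not its eventual fate. To our knowledge it was not known, for any value of the coupling, that the particle comes to rest. The difficulty is that a boson of arbitrarily small energy can carry any momentum. There is no isolated mass shell, an induction on the energy makes no progress, and the particle is not confined.

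We prove that the particle does come to rest, for all nonzero couplings and all infrared exponents for which the Hamiltonian is stable. This includes the exponent that gives linear friction. The motion is sub-ballistic, with a power law. When the form factor does not vanish at any frequency, we also show that the radiation carries off exactly the energy in excess of the ground state energy. This identity determines the nature of the spectrum at all energies, and it implies that the mean velocity tends to zero.

Section \ref{sec:model} defines the model, and Section \ref{sec:results} states the results and explains the method.

\section{Description of the model}\label{sec:model}

\subsection{The Fock space of the medium}

Let $d\ge1$ and $\gh:=L^2(\R^d\times\R^3)$. We write $\kappa=(\xi,k)$, where $\xi\in\R^d$ is the momentum of a boson and $\omega:=|k|$ is its energy. Let $\cF$ be the symmetric Fock space over $\gh$, with annihilation and creation operators $b$ and $b^*$. We set
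\[
\phi(f):=b(f)+b^*(f),\qquad H_f:=\dd\Gamma(\omega),\qquad P_f:=\dd\Gamma(\xi).
\]
Let $\gh_0$ be the space of those $f$ for which $\|f\|_0:=\|(1+\omega^{-1})^{1/2}f\|$ is finite. For $f\in\gh_0$,
\begin{equation}\label{eq:fieldbounds}
\|b(f)\psi\|\le\|\omega^{-1/2}f\|\,\|H_f^{1/2}\psi\|,\qquad
\|\phi(f)\psi\|\le2\|f\|_0\|(H_f+1)^{1/2}\psi\|.
\end{equation}

\subsection{The Hamiltonian}

The form factor is $h(\xi,k):=g\,\sigma(\xi)\,|k|^\mu\rho(|k|)$. The following hypothesis is in force throughout.

\begin{hypo}\label{hyp}
We have $g\in\R\setminus\{0\}$ and $\mu>-1$. The function $\sigma\in\mathcal S(\R^d)$ satisfies $\sigma(-\xi)=\overline{\sigma(\xi)}$ and $\sigma(0)\neq0$. The function $\rho\in\mathcal S(\R)$ is real and $\rho(0)\ne0$.
\end{hypo}

The condition $\mu>-1$ says exactly that $h\in\gh_0$. The model of \cite{BDB} corresponds to $\mu=-1/2$. We denote the first zero of $\rho$ by
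\[
\Lambda:=\inf\{\omega>0:\rho(\omega)=0\}\in(0,\infty].
\]
For instance, $\Lambda=\infty$ if $\rho$ is a Gaussian.

The Hamiltonian acts on $L^2(\R^d_x)\otimes\cF$. With $p=-i\nabla_x$, it is
\[
H:=\tfrac12p^2+H_f+\phi(e^{-i\xi\cdot x}h).
\]
It commutes with $p+P_f$, and is unitarily equivalent to $\int^\oplus H(P)\,\dd P$, where
\begin{equation}\label{eq:HP}
H(P):=\tfrac12(P-P_f)^2+H_f+\phi(h).
\end{equation}
By \eqref{eq:fieldbounds} and the Kato--Rellich theorem, $H(P)$ is self-adjoint on the domain $\cD:=D(H_f)\cap D(P_f^2)\subset\cF$. In the fibre $P$, the momentum of the particle is $p=P-P_f$, and
\begin{equation}\label{eq:kick}
H(P+\eta)=H(P)+\eta\cdot p+\tfrac12\eta^2,\qquad p^2+H_f\le C(H(P)+C),
\end{equation}
with $C$ independent of $P$. We set $E_0:=\inf_P\inf\spec H(P)$. It is known that $\spec H(P)=[E_0,\infty)$ for all $P$ \cite{DFS}, but we shall not use this. When $P$ is fixed, we write
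\[
\Pi_E:=\one(H(P)\le E),\qquad \psi_t:=e^{-itH(P)}\psi .
\]

\subsection{The radiated energy}

For $\psi\in D(H_f^{1/2})$, define $\bb\psi\in\gh\otimes\cF$ by $(\bb\psi)(\kappa):=\omega^{1/2}b(\kappa)\psi$. Then $\|\bb\psi\|^2$ is the energy of the field. Let
\[
K:=\int^\oplus\big(H(P-\xi)+\omega\big)\,\dd\kappa,\qquad \tilde h:=\omega^{1/2}h .
\]
We recall the pull-through formula \cite{Fr}. If $\psi\in\cD$ and $H(P)\psi\in D(H_f^{1/2})$, then for almost every $\kappa$ we have $b(\kappa)\psi\in\cD$ and
\begin{equation}\label{eq:pull}
\big(H(P-\xi)+\omega\big)b(\kappa)\psi=b(\kappa)H(P)\psi-h(\kappa)\psi .
\end{equation}
Hence, for $\psi\in\Ran\Pi_E$,
\begin{equation}\label{eq:duhamel}
e^{itK}\bb\psi_t=\bb\psi-i\int_0^te^{i\tau K}(\tilde h\otimes\psi_\tau)\,\dd\tau .
\end{equation}

\begin{defi}
The outgoing radiation of $\psi\in\Ran\Pi_E$, and the radiated energy, are
\[
\bb_+\psi:=\operatorname*{w-lim}_{t\to\infty}e^{itK}\bb\psi_t,\qquad \cE_+(\psi):=\|\bb_+\psi\|^2 .
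\]
\end{defi}

Proposition \ref{prop:out} shows that the limit exists, and that $\cE_+(\psi)$ is the energy of the waves that leave to infinity.

\section{Main results}\label{sec:results}

Our first result bounds the distance travelled by the particle.

\begin{theo}[Sub-ballistic motion]\label{thm:sub}
Let $\gamma:=(d+4\mu+6)^{-1}$. For every $E\in\R$ there is a constant $C$ such that, for all $t\ge1$,
\[
\Big\|\int_0^te^{isH}p\,e^{-isH}\,\dd s\ \one(H\le E)\Big\|\le C\,t^{1-\gamma}.
\]
Consequently, for all $\psi\in L^2(\R^d)\otimes\cF$ and all $\alpha>1-\gamma$,
\[
\lim_{t\to\infty}\big\|\one(|x|\ge t^\alpha)\,e^{-itH}\psi\big\|=0 .
\]
\end{theo}

\begin{rema}
\begin{itemize}
\item[1)] The integral is the displacement $x(t)-x(0)$. For $\mu=-1/2$ the exponent is $(d+3)/(d+4)$.
\item[2)] We do not claim that $\gamma$ is optimal. Fermi's Golden Rule gives a slow particle of momentum $P$ a lifetime of order $|P|^{-(d+4\mu+4)}$. This suggests a displacement of order $t^{1-1/(d+4\mu+4)}$ at small coupling, rather than a bounded one. No lower bound is proved here.
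\end{itemize}
\end{rema}

The next three theorems concern energies below $E_0+\Lambda$. They hold at all energies if $\rho$ has no positive zero.

\begin{theo}[Complete dissipation]\label{thm:diss}
For all $P\in\R^d$, $E<E_0+\Lambda$ and $\psi\in\Ran\Pi_E$,
\[
\cE_+(\psi)=\langle\psi,(H(P)-E_0)\psi\rangle .
\]
\end{theo}

\begin{theo}[Absolutely continuous spectrum]\label{thm:ac}
For all $P\in\R^d$, the spectrum of $H(P)$ in $(E_0,E_0+\Lambda)$ is purely absolutely continuous. If $E_0$ is an eigenvalue of $H(P)$, then $P=0$ and this eigenvalue is simple.
\end{theo}

\begin{theo}[Return to rest]\label{thm:rest}
Let $P\in\R^d$ and $E<E_0+\Lambda$, and let $\psi\in\Ran\Pi_E$ be a unit vector.
\begin{itemize}
\item[(i)] We have $\langle\psi_t,p\,\psi_t\rangle\to0$ as $t\to\infty$.
\item[(ii)] If $\mu>-1/2$, then $H(0)$ has a normalized eigenvector $\Omega_0$ with eigenvalue $E_0$. The momentum distribution of the particle converges to that of $\Omega_0$: for all $y\in\R^d$,
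\[
\lim_{t\to\infty}\langle\psi_t,e^{iy\cdot p}\psi_t\rangle=\langle\Omega_0,e^{-iy\cdot P_f}\Omega_0\rangle .
\]
\end{itemize}
\end{theo}

\begin{rema}
\begin{itemize}
\item[1)] Let $\Lambda=\infty$. Then $H(P)$ is purely absolutely continuous for all $P\ne0$ and all $g\neq0$. By \eqref{eq:kick}, density and dominated convergence in $P$, part (i) extends to every state in the form domain of $H$.
\item[2)] The condition $\Lambda=\infty$ is of the same kind as the Wiener condition of \cite{KSK}. Above $E_0+\Lambda$ we only prove Theorem \ref{thm:sub}. We also leave aside the existence of $\Omega_0$ when $\mu\le-1/2$.
\end{itemize}
\end{rema}

The starting point of the proofs is the idea used by Barbaroux, Faupin and Guillot \cite{BFG} to cross the thresholds of a model of weak interactions. They conjugate with the generator $a$ of translations in the one-particle energy. This operator is only maximal symmetric, but $[\omega,ia]=1$ at every energy, and the price of the threshold is a real interpolation condition on the form factor. The operator $a$ goes back to H\"ubner and Spohn \cite{HS}; see also \cite{GGM}, and \cite{DFS} for the present model.

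A perturbative Mourre estimate is not available at large coupling. We use instead that $a$ commutes with $\xi$, so that $[K,ia]=1$ holds exactly, whatever the recoil and the coupling. We apply this relation to $\bb\psi_t$. Because of the weight $\omega^{1/2}$ in $\bb$, the regularity needed at the threshold holds for all $\mu>-1$. In Section \ref{sec:conj} we deduce that the field splits into outgoing radiation and a cloud bound to the particle, and we prove Theorem \ref{thm:sub}.

In Section \ref{sec:proofs} we discard the outgoing radiation by passing to a limit. This leaves an eigenvector in a representation of the canonical commutation relations that need not be the Fock one. The main step is to show that such an eigenvector is a ground state. Its $n$-boson emission amplitudes must vanish on the energy shell, and they turn out to be Laplace transforms that can be inverted. The conclusion is in the spirit of the stability theorem of \cite{HKT}, which we do not use.

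Appendix \ref{app:gns} constructs the limiting representations. Appendix \ref{app:PF} deals with the bottom of the spectrum.

\section{Escape of the radiation and sub-ballistic motion}\label{sec:conj}

\subsection{The conjugate operator and the regularity of the form factor}

The map $f\mapsto\omega f(\xi,\omega\theta)$ identifies $\gh$ with $L^2(\R_+,\dd\omega;\mathfrak g)$, where $\mathfrak g=L^2(\R^d\times S^2)$. Translations to the right in $\omega$ form a semigroup of isometries, whose generator is maximal symmetric. As in \cite{JP,Ge}, we dilate it. Extending functions by zero, we regard $\gh$ as a subspace of $\hat\gh:=L^2(\R,\dd\omega;\mathfrak g)$, on which
\[
a:=i\partial_\omega
\]
is self-adjoint. The formula for $K$ defines a self-adjoint operator on $\hat\gh\otimes\cF$ that is reduced by $\gh\otimes\cF$. Since $a$ commutes with $\xi$,
\begin{equation}\label{eq:cov}
e^{itK}F(a)e^{-itK}=F(a+t)
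\end{equation}
for every bounded Borel function $F$. This is a Weyl relation, so $K$ has purely absolutely continuous spectrum.

\begin{lem}\label{lem:reg}
The function $\varepsilon(r):=\int_r^\infty\|\one(|a|\ge s)\tilde h\|\,\dd s$ is finite on $[0,\infty)$, and $\varepsilon(r)=O(r^{-\mu-1})$ as $r\to\infty$.
\end{lem}

\begin{proof}
In $\hat\gh$ we have $\tilde h=g\,\sigma(\xi)\,\omega_+^{\mu+3/2}\rho(\omega)$. Its Fourier transform in $\omega$ is $O(|s|^{-\mu-5/2})\sigma(\xi)$. To see this, split the integral smoothly at $\omega=1/|s|$ and integrate by parts repeatedly in the outer piece. Hence $\|\one(|a|\ge s)\tilde h\|=O(s^{-\mu-2})$.
\end{proof}

\subsection{Outgoing radiation and bound cloud}

\begin{prop}\label{prop:out}
Fix $P$ and $E$. The limit $\bb_+\psi$ exists for all $\psi\in\Ran\Pi_E$. The operator $\bb_+$ is bounded on $\Ran\Pi_E$, and $\bb_+e^{-itH(P)}=e^{-itK}\bb_+$. Moreover, for each $r\ge1$ there is a bounded operator $C_r:\Ran\Pi_E\to\hat\gh\otimes\cF$ with the following properties.
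\begin{itemize}
\item[(i)] For $t\ge2r$,
\[
\big\|\bb\psi_t-\one(a\ge r)e^{-itK}\bb_+\psi-\one(a<r)e^{-itK}\bb\psi-C_r\psi_t\big\|\le2\varepsilon(r)\|\psi\| .
\]
\item[(ii)] If $T_M$ are contractions on $\hat\gh$ and $T_M\to0$ strongly, then $\|(T_M\otimes1)C_r\|\to0$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{eq:cov}, for all real $s$ and $\tau$,
\[
\|\one(a\ge s)e^{i\tau K}(\tilde h\otimes\psi_\tau)\|=\|\one(a\ge s+\tau)\tilde h\|\,\|\psi\| .
\]
By Lemma \ref{lem:reg} and \eqref{eq:duhamel}, $\one(a\ge s)e^{itK}\bb\psi_t$ converges in norm for every $s$. Since $\|\bb\psi_t\|\le C\|\psi\|$ by \eqref{eq:kick}, the weak limit exists and is bounded. The intertwining relation is then immediate. Taking $s=r-t$ and integrating over $\tau\ge t$, we get
\begin{equation}\label{eq:outzone}
\big\|\one(a\ge r)\big(\bb\psi_t-e^{-itK}\bb_+\psi\big)\big\|\le\varepsilon(r)\|\psi\| .
\end{equation}

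Next, we rewrite \eqref{eq:duhamel} as
\[
\bb\psi_t=e^{-itK}\bb\psi-i\int_0^te^{-i\tau K}\big(\tilde h\otimes e^{i\tau H(P)}\psi_t\big)\,\dd\tau
\]
and apply $\one(a<r)$. The integrand then has norm $\|\one(a<r-\tau)\tilde h\|\,\|\psi\|$, so the range $\tau\ge2r$ contributes at most $\varepsilon(r)\|\psi\|$. Together with \eqref{eq:outzone}, this gives (i) with
\[
C_r\varphi:=-i\,\one(a<r)\int_0^{2r}e^{-i\tau K}\big(\tilde h\otimes e^{i\tau H(P)}\varphi\big)\,\dd\tau .
\]

By \eqref{eq:kick} and Duhamel's formula, $\xi\mapsto e^{-i\tau H(P-\xi)}\Pi_E$ is bounded and norm continuous. Approximate it by step functions. For each $\tau$, the integrand in $C_r$ is then seen to be a norm limit of finite sums of maps $\varphi\mapsto f\otimes B\varphi$, with $f\in\hat\gh$ and $B$ bounded. Such maps have property (ii), also after multiplication by $\one(a<r)$. Dominated convergence in $\tau$ concludes the proof.
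\end{proof}

\subsection{Proof of Theorem \ref{thm:sub}}

We work in a fibre. The constants depend on $E$ but not on $P$. Let $\psi\in\Ran\Pi_E$ be a unit vector and let $T\ge1$. Set $\theta:=\int_0^1\one_{[-s,T+s]}\,\dd s$ and
\[
u:=\|\theta\|_2^{-2}\int\theta(t)^2\langle\psi_t,p\,\psi_t\rangle\,\dd t .
\]
By \eqref{eq:kick}, $|u|\le C$.

\medskip
\noindent\textbf{Step 1.} \emph{The emitted energy is bounded.} For $\xi\in\R^d$, let
\[
G_\xi(t):=\theta(t)e^{itH(P-\xi)}\psi_t,\qquad \hat G_\xi(\omega):=\int e^{it\omega}G_\xi(t)\,\dd t .
\]
By Plancherel's theorem,
\[
\dd S_\xi:=(2\pi\|\theta\|_2^2)^{-1}\|\hat G_\xi(\omega)\|^2\,\dd\omega
\]
is a probability measure on $\R$. By \eqref{eq:duhamel}, the integral of $e^{itK}(\tilde h\otimes\psi_t)$ over any interval has norm at most $2\sup_t\|\bb\psi_t\|\le C$. As $\theta$ is an average of indicator functions of intervals, the same is true of its integral against $\theta$. Since $\|\theta\|_2^2\ge T$, this gives
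\begin{equation}\label{eq:flux}
T\int|\sigma(\xi)|^2\int_0^\infty\omega^{2\mu+3}\rho(\omega)^2\,\dd S_\xi(\omega)\,\dd\xi\le C .
\end{equation}

\medskip
\noindent\textbf{Step 2.} \emph{A moving particle emits.} By \eqref{eq:kick},
\[
i\dot G_\xi(t)=e^{itH(P-\xi)}\big(i\theta'(t)+\theta(t)(\xi\cdot p-\tfrac12\xi^2)\big)\psi_t .
\]
Therefore, for $|\xi|\le1$,
\[
\int\omega\,\dd S_\xi=\xi\cdot u-\tfrac12\xi^2,\qquad \int\omega^2\,\dd S_\xi\le C(T^{-1}+\xi^2).
\]
With $\omega_0:=\min(1,\Lambda/2)$, we obtain
\[
\int_0^{\omega_0}\omega\,\dd S_\xi\ \ge\ \int\omega\,\dd S_\xi-\frac1{\omega_0}\int\omega^2\,\dd S_\xi\ \ge\ \xi\cdot u-C_1(\xi^2+T^{-1}).
\]
Consider the set
\[
B:=\{\xi:\ |\xi|\le c|u|,\ \ \xi\cdot u\ge\tfrac12c|u|^2\}.
\]
Choose $c>0$ so small that $4C_1c\le1$, and that $|\xi|\le1$ and $|\sigma(\xi)|\ge|\sigma(0)|/2$ on $B$. Then either $|u|^2\le8C_1/(cT)$, or
\[
\int_0^{\omega_0}\omega\,\dd S_\xi\ge c|u|^2/8\qquad\text{for all }\xi\in B .
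\]
The volume of $B$ is a fixed positive multiple of $|u|^d$. In the second case, \eqref{eq:flux} and Jensen's inequality with exponent $2\mu+3>1$ therefore give $T|u|^{d+4\mu+6}\le C$. Since $\gamma<1/2$, we have $|u|\le CT^{-\gamma}$ in both cases.

\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.} Let $X_T:=\int_0^Te^{itH(P)}p\,e^{-itH(P)}\,\dd t$. Step 2 gives $|\langle\psi,X_T\psi\rangle|\le CT^{1-\gamma}$. The components of $X_T$ are symmetric, so $\|\Pi_EX_T\Pi_E\|\le CT^{1-\gamma}$ for every $E$. The operator
\[
Y:=\int_0^\infty e^{-sH(P)}(1-\Pi_{E+1})\,p\,\Pi_E\,e^{sH(P)}\,\dd s
\]
is bounded and satisfies $[H(P),Y]=(1-\Pi_{E+1})p\,\Pi_E$. Hence
\[
\|(1-\Pi_{E+1})X_T\Pi_E\|\le2\|Y\|\le C .
\]
Using the previous bound with $E+1$ in place of $E$, we obtain the first statement of the theorem.

The vectors $\chi(H)\varphi$, with $\chi\in\mathrm C_0^\infty(\R)$ and $\varphi\in D(x)$, are dense and belong to $D(x)$. On them, $e^{itH}xe^{-itH}=x+X_t$. The second statement follows from Chebyshev's inequality and density. \qed

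\section{Proofs of Theorems \ref{thm:diss}, \ref{thm:ac} and \ref{thm:rest}}\label{sec:proofs}

Subsection \ref{ss:rep} introduces a class of representations in which part of the field energy may be located at infinity. Subsection \ref{ss:lim} shows that they describe the dynamics at large times. Subsection \ref{ss:eig} analyzes their eigenvectors, and Subsection \ref{ss:main} draws the conclusions.

\subsection{Finite energy representations}\label{ss:rep}

Representations of this kind are classical in the study of the infrared problem; see \cite{DG2}. We use the same symbols as in Fock space.

\begin{defi}\label{def:rep}
A finite energy representation is a separable Hilbert space $\cG$ equipped with unitary operators $W(f)$, $f\in\gh_0$, and with strongly commuting self-adjoint operators $H_f\ge0$ and $P_f=(P_f^1,\dots,P_f^d)$, such that the following hold.
\begin{itemize}
\item[(R1)] We have $W(f)W(f')=e^{-i\operatorname{Im}\langle f,f'\rangle}W(f+f')$, and $W(tf)=e^{it\phi(f)}$ for real $t$, with $\phi(f)$ self-adjoint.
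\item[(R2)] We have $e^{i(tH_f+y\cdot P_f)}W(f)e^{-i(tH_f+y\cdot P_f)}=W(e^{i(t\omega+y\cdot\xi)}f)$.
\item[(R3)] We have $D(H_f^{1/2})\subset D(\phi(f))$. With $b(f):=\frac12(\phi(f)+i\phi(if))$,
\[
\sum_j\|b(\omega^{1/2}e_j)\Phi\|^2\le\|H_f^{1/2}\Phi\|^2
\]
for every finite orthonormal family $(e_j)$ in $D(\omega^{1/2})$.
\end{itemize}
\end{defi}

By (R3), each $\Phi\in D(H_f^{1/2})$ determines a function $\kappa\mapsto b(\kappa)\Phi$ such that $b(f)\Phi=\int\overline{f(\kappa)}\,b(\kappa)\Phi\,\dd\kappa$ and $\bb\Phi:=\omega^{1/2}b(\cdot)\Phi\in\gh\otimes\cG$. We define the \emph{energy at infinity} by
\[
\cE_\infty(\Phi):=\|H_f^{1/2}\Phi\|^2-\|\bb\Phi\|^2\ge0 .
\]
It vanishes in Fock space.

The bounds \eqref{eq:fieldbounds} follow from (R1) and (R3). Thus \eqref{eq:HP} defines self-adjoint operators $H(Q)$ on a common domain $\cD\subset\cG$, and \eqref{eq:kick} holds. The pull-through formula \eqref{eq:pull} holds as well. Indeed, by (R1) and (R2),
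\[
[H_f,b^*(f)]=b^*(\omega f),\qquad[P_f,b^*(f)]=b^*(\xi f),\qquad[\phi(h),b^*(f)]=\langle h,f\rangle
\]
for compactly supported $f$, on vectors of bounded spectral support for $(H_f,P_f)$. This gives \eqref{eq:pull} tested against a countable core, and one concludes by self-adjointness.

The following lemma is standard; compare \cite[Section 4]{DG1}.

\begin{lem}\label{lem:fact}
Let $\delta>0$, and let $\mathfrak k$ be a closed subspace of $\one(\omega\ge\delta)\gh$ that is invariant under all $e^{i(t\omega+y\cdot\xi)}$. Then $\cG\simeq\cF(\mathfrak k)\otimes\cG'$, where the $W(f)$ with $f\in\mathfrak k$ act as the Fock representation on the first factor. Moreover,
\[
H_f=\dd\Gamma(\omega)+H',\qquad P_f=\dd\Gamma(\xi)+P',
\]
where $H'\ge0$ and $P'$ are commuting self-adjoint operators on $\cG'$.
\end{lem}

\begin{proof}
Let $\cG'$ be the common kernel of the $b(f)$, $f\in\mathfrak k$. By (R2) it reduces $H_f$ and $P_f$, and we let $H'$ and $P'$ be the restrictions. Let $\Omega$ be the Fock vacuum. The map $W(f)\Omega\otimes\Phi\mapsto W(f)\Phi$ extends to an isometry that intertwines all the operators in question.

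The orthogonal complement of its range reduces $H_f$ and the $W(f)$, $f\in\mathfrak k$. Suppose that this complement is not zero. Choose in it a vector $\Phi\neq0$ whose spectral support for $H_f$ is within $\delta/2$ of the bottom of the spectrum on that subspace. By (R2), $b(f)$ lowers $H_f$ by at least $\delta$. Hence $b(f)\Phi=0$ for all $f\in\mathfrak k$. Thus $\Phi\in\cG'$, a contradiction.
\end{proof}

Let $\gh_c$ be the space of coupled modes. It consists of the $f\in\gh$ that depend only on $(\xi,\omega)$ and vanish where $h$ does. We apply Lemma \ref{lem:fact} to $\gh_\delta:=\one(\omega\ge\delta)\gh_c$ and write $H'_\delta$, $P'_\delta$ for the resulting operators. Let $H_\delta(Q)$ be the operator \eqref{eq:HP} on $\cF(\gh_\delta)$ with form factor $\one(\omega\ge\delta)h$. Let $h_\delta:=\one(\omega<\delta)h$. Then
\begin{equation}\label{eq:split}
H(Q)=H_\delta(Q-P'_\delta)+H'_\delta+\phi(h_\delta),\qquad\pm\phi(h_\delta)\le\eta_\delta(H_f+1),
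\end{equation}
where $\eta_\delta:=\|\omega^{-1/2}h_\delta\|\to0$ as $\delta\to0$.

The number $E_\delta:=\inf_Q\inf\spec H_\delta(Q)$ satisfies
\begin{equation}\label{eq:Edelta}
E_0\le E_\delta\le E_0+\eta_\delta^2 .
\end{equation}
The first inequality holds because $\cF(\gh_\delta)\subset\cF$. The second follows from \eqref{eq:split} in Fock space, where $H'_\delta+\phi(h_\delta)\ge-\eta_\delta^2$. Finally, if $\pi_\delta$ denotes the projection onto $\gh_\delta$, then
\begin{equation}\label{eq:Hprime}
\langle\Phi,H'_\delta\Phi\rangle=\|H_f^{1/2}\Phi\|^2-\|(\pi_\delta\otimes1)\bb\Phi\|^2\ge\cE_\infty(\Phi).
\end{equation}
Letting $\delta\to0$ in \eqref{eq:split}--\eqref{eq:Hprime} proves the next lemma.

\begin{lem}\label{lem:lower}
In every finite energy representation, for all $Q\in\R^d$ and $\Phi\in\cD$,
\[
\langle\Phi,H(Q)\Phi\rangle\ge E_0\|\Phi\|^2+\cE_\infty(\Phi).
\]
\end{lem}

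\subsection{Limits of the dynamics}\label{ss:lim}

In the next statement, $\lim_n$ denotes the limit along an arbitrary free ultrafilter on $\mathbb N$.

\begin{prop}\label{prop:limit}
Let $\psi_n\in\Ran\Pi_E\subset\cF$ be unit vectors. Let $t_n\to\infty$ be such that, for every $r$,
\begin{equation}\label{eq:late}
\|\one(a<r-t_n)\bb\psi_n\|+\|\one(a<r-t_n)\bb_+\psi_n\|\to0 .
\end{equation}
Set $\varphi_n:=e^{-it_nH(P)}\psi_n$. There exist a finite energy representation and a unit vector $\Psi\in\cD$ such that:
\begin{itemize}
\item[(i)] $\langle\Psi,T\Psi\rangle=\lim_n\langle\varphi_n,T\varphi_n\rangle$ for $T=H(Q)$, $T=H_f$ and $T=e^{iy\cdot P_f}$;
\item[(ii)] $\|b(f)\Psi\|=\lim_n\|b(f)\varphi_n\|$ for all $f\in\gh_0$;
\item[(iii)] $\|(H(P)-\lambda)\Psi\|\le\lim_n\|(H(P)-\lambda)\varphi_n\|$ for all $\lambda\in\R$;
\item[(iv)] $\cE_\infty(\Psi)=\lim_n\cE_+(\psi_n)$.
\end{itemize}
\end{prop}

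\begin{proof}
The representation and properties (i)--(iii) are obtained in Appendix \ref{app:gns}. We prove (iv).

Fix an orthonormal basis of $\gh$ contained in $D(\omega^{1/2})$, and let $J_M$ project onto its first $M$ vectors. Let $T_M:=\one(\omega>0)-J_M$, which tends strongly to $0$ on $\hat\gh$. By (i) and (ii),
\[
\cE_\infty(\Psi)=\lim_{M\to\infty}\lim_n\|T_M\bb\varphi_n\|^2 .
\]
Let $w_n:=e^{-it_nK}\bb_+\psi_n\in\gh\otimes\cF$. By \eqref{eq:cov} and \eqref{eq:late}, $\one(a<r)w_n\to0$ for every $r$. Since $J_M$ has finite rank, this implies $J_Mw_n\to0$. Therefore $\lim_n\|T_Mw_n\|^2=\lim_n\cE_+(\psi_n)$. On the other hand, Proposition \ref{prop:out}(i) and \eqref{eq:late} give
\[
\lim_n\|T_M(\bb\varphi_n-w_n)\|\le2\varepsilon(r)+\|T_MC_r\| .
\]
We let $M\to\infty$, using Proposition \ref{prop:out}(ii), and then $r\to\infty$.
\end{proof}

\subsection{Eigenvectors in finite energy representations}\label{ss:eig}

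Throughout this subsection, $\Psi$ is a unit vector in a finite energy representation, and
\[
H(P)\Psi=\lambda\Psi,\qquad\lambda<E_0+\Lambda .
\]
We denote by $\cK$ the smallest closed subspace that contains $\Psi$ and reduces every $H(Q)$.

\begin{prop}\label{prop:passive}
For all $Q\in\R^d$, we have $H(Q)\ge\lambda$ on $\cK$.
\end{prop}

\begin{proof}
Set $L(Q):=H(Q)-\lambda$ and $L_+(Q):=\max(L(Q),0)$. By Lemma \ref{lem:lower},
\begin{equation}\label{eq:Lbound}
L(Q)\ge E_0-\lambda>-\Lambda .
\end{equation}
Let $\Xi$ be an open ball centred at $0$ on which $\sigma$ does not vanish. For points $z_j=(\xi_j,\omega_j)\in\Xi\times(0,\infty)$, write
\[
Q_n:=P-\xi_1-\dots-\xi_n,\qquad\nu_n:=\omega_1+\dots+\omega_n .
\]
We shall prove the following statement for all $n\ge1$.
\begin{itemize}
\item[$(S_n)$] For all $\xi_1,\dots,\xi_n\in\Xi$ and all bounded Borel functions $f_j$,
\[
\one(L(Q_n)<0)\,f_{n-1}(L(Q_{n-1}))\cdots f_1(L(Q_1))\Psi=0 .
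\]
\end{itemize}
This suffices, because $f_j=1$ is allowed and any two momenta are joined by finitely many steps in $\Xi$.

Define vectors, symmetric in $z_1,\dots,z_n$, by $\Theta_0:=\Psi$, $Y_0:=0$ and
\[
Y_n:=\sum_{j=1}^n\Theta_{n-1}(z_1,\dots,\widehat{z_j},\dots,z_n),\qquad\Theta_n:=-(L_+(Q_n)+\nu_n)^{-1}Y_n .
\]
If $(S_n)$ holds, then
\begin{equation}\label{eq:theta}
(L(Q_n)+\nu_n)\Theta_n=-Y_n .
\end{equation}
This equation also holds for $n=0$. Along with $(S_n)$ we shall prove:
\begin{itemize}
\item[$(T_n)$] For all $z_1,\dots,z_{n-1}$ and almost all $\kappa=(\xi,k)\in\Xi\times\R^3$,
\[
b(\kappa)\Theta_{n-1}(z_1,\dots,z_{n-1})=h(\kappa)\,\Theta_n(z_1,\dots,z_{n-1},(\xi,|k|)).
\]
\end{itemize}
Let $n\ge1$, and assume that $(S_j)$ and $(T_j)$ hold for $j<n$.

\medskip
\noindent\textbf{Step 1.} \emph{The equation for $n$ bosons.} Fix $z_1,\dots,z_{n-1}$ and set $z_n=(\xi,|k|)$. We apply \eqref{eq:pull} to $\Theta_{n-1}$. Using \eqref{eq:theta} for $n-1$, and $(T_{n-1})$ if $n\ge2$, we find
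\begin{equation}\label{eq:nboson}
(L(Q_n)+\nu_n)\,b(\kappa)\Theta_{n-1}=-h(\kappa)Y_n
\end{equation}
for almost all $\kappa\in\Xi\times\R^3$. The function $\omega^{1/2}b(\kappa)\Theta_{n-1}$ is square integrable, and $h$ is continuous and nonzero for $\xi\in\Xi$ and $0<|k|<\Lambda$. Restricting to a generic ray in $k$, we reach the following conclusion.

Fix $\xi_1,\dots,\xi_{n-1}$. For almost every $\xi_n\in\Xi$ and all rational $\omega_1,\dots,\omega_{n-1}>0$, there is $v\in L^2_{\rm loc}((0,\Lambda);\cG)$ such that
\begin{equation}\label{eq:v}
(L(Q_n)+\nu_n)\,v(\omega_n)=Y_n\qquad\text{for almost all }\omega_n\in(0,\Lambda).
\end{equation}
We fix such a $\xi_n$ for the moment.

\medskip
\noindent\textbf{Step 2.} \emph{$Y_n$ is a Laplace transform.} Let
\[
\partial:=\{\tau\in[0,\infty)^n:\min_j\tau_j=0\},
\]
with its surface measure. Unfold the recursion for $\Theta_{n-1}$, and write each resolvent as the integral of a semigroup. With $\underline\omega=(\omega_1,\dots,\omega_n)$, this gives
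\[
Y_n=(-1)^{n-1}\int_\partial e^{-\underline\omega\cdot\tau}U(\tau)\,\dd\tau .
\]
On the sector $\tau_1>\dots>\tau_n=0$, the integrand is given by
\begin{equation}\label{eq:U}
U(\tau)=e^{-(\tau_{n-1}-\tau_n)L_+(Q_{n-1})}\cdots e^{-(\tau_1-\tau_2)L_+(Q_1)}\Psi .
\end{equation}
On the other sectors, it is obtained by permuting the pairs $(\xi_j,\tau_j)$. In particular $\|U(\tau)\|\le1$. For $n=1$, the set $\partial$ is a point and $U=\Psi$.

Let $\cG=\int^\oplus\cG_\ell\,\dd m(\ell)$ be a spectral representation of $L(Q_n)$, and let $U_\ell(\tau)$ be a jointly measurable version of the components of $U(\tau)$. By Fubini's theorem, for $m$-almost every $\ell$, the function $e^{-c|\tau|}\|U_\ell(\tau)\|$ is integrable for all $c>0$. For such $\ell$, the function
\[
y_\ell(\underline\omega):=\int_\partial e^{-\underline\omega\cdot\tau}U_\ell(\tau)\,\dd\tau
\]
is analytic in the region where all $\operatorname{Re}\omega_j>0$.

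\medskip
\noindent\textbf{Step 3.} \emph{Vanishing on the energy shell.} By \eqref{eq:v}, for rational $\omega_1,\dots,\omega_{n-1}$ and every compact interval $I\subset(0,\Lambda)$,
\[
\int\int_I\frac{\|y_\ell(\underline\omega)\|^2}{|\ell+\nu_n|^2}\,\dd\omega_n\,\dd m(\ell)<\infty .
\]
Hence, for $m$-almost every $\ell$, the continuous function $y_\ell$ vanishes at $\omega_n=-\ell-\nu_{n-1}$ whenever this number lies in $(0,\Lambda)$. By \eqref{eq:Lbound}, it is always smaller than $\Lambda$. By continuity, for $m$-almost every $\ell<0$, the function $y_\ell$ therefore vanishes on the whole simplex
\[
\{\underline\omega:\ \omega_j>0,\ \ \omega_1+\dots+\omega_n=|\ell|\}.
\]
By analyticity, it vanishes at the points $\omega_j=|\ell|/n+i\eta_j$, for all $\eta\in\R^n$ with $\sum_j\eta_j=0$.

The natural map from $\partial$ to $\R^n/\R(1,\dots,1)$ is a bijection with constant Jacobian, and $\eta\cdot\tau$ depends only on the class of $\tau$. We have thus shown that the Fourier transform of the integrable function
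\[
\tau\mapsto e^{-|\ell|(\tau_1+\dots+\tau_n)/n}\,U_\ell(\tau)
\]
is zero. It follows that $\one(L(Q_n)<0)U(\tau)=0$ for almost every $\tau$. By continuity, this holds for all $\tau$ in the sector of \eqref{eq:U}.

The exponentials $e^{-s\ell}$, $s>0$, span a dense subspace of $\mathrm C_0([0,\infty))$. By $(S_j)$ for $j<n$, only the values of $f_j$ on $[0,\infty)$ matter in $(S_n)$. We obtain $(S_n)$ for almost every $\xi_n$. It extends to every $\xi_n\in\Xi$, since $\chi(L(Q))$ is norm continuous in $Q$ for $\chi\in\mathrm C_0^\infty((-\infty,0))$.

\medskip
\noindent\textbf{Step 4.} \emph{Proof of $(T_n)$.} Now \eqref{eq:theta} holds for $n$. Comparing it with \eqref{eq:nboson}, we see that
\[
b(\kappa)\Theta_{n-1}-h(\kappa)\Theta_n\in\operatorname{Ker}(L(Q_n)+\nu_n).
\]
Since $\cG$ is separable, for each $\xi_n$ this kernel is trivial for all but countably many $\omega_n$. This proves $(T_n)$.
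\end{proof}

\begin{prop}\label{prop:eig}
We have $\cE_\infty(\Psi)=\lambda-E_0$.
\end{prop}

\begin{proof}
Lemma \ref{lem:lower} gives $\cE_\infty(\Psi)\le\lambda-E_0$. We prove the converse.

\medskip
\noindent\textbf{Step 1.} \emph{$\cK$ is invariant under the coupled fields.} Let $Z$ be the projection onto $\cK$. It preserves $\cD$ and commutes with every $H(Q)$. By \eqref{eq:kick}, it commutes with $P_f$ on $\cD$, which is a core. Hence it commutes with $e^{iy\cdot P_f}$, and therefore, on $\cD$, with $H_f+\phi(e^{iy\cdot\xi}h)$ for all $y$.

Averaging over $y$ with Gaussian weights, we find that $Z$ commutes with $H_f+\phi(e^{-s\xi^2}h)$. Since $\|e^{-s\xi^2}h\|_0\to0$ as $s\to\infty$, it commutes separately with $H_f$ and with $\phi(h)$. By (R2), it commutes on $\cD$ with every $\phi(e^{i(t\omega+y\cdot\xi)}h)$.

The real span of the functions $e^{i(t\omega+y\cdot\xi)}h$ is dense in $\gh_c\cap\gh_0$. Indeed, let $f\in\gh_c\cap\gh_0$ be orthogonal to it for the real part of the scalar product of $\gh_0$. Integrating $(1+\omega^{-1})\bar fh$ over the spheres $|k|=\omega$ gives an integrable function $w(\xi,\omega)$, supported in $\omega\ge0$, whose Fourier transform has zero real part. So $w(\xi,\omega)+\overline{w(-\xi,-\omega)}=0$, which forces $w=0$ and $f=0$.

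By \eqref{eq:fieldbounds}, $Z$ thus commutes on $\cD$ with $\phi(f)$ for all $f\in\gh_\delta$. In the factorization of Lemma \ref{lem:fact}, $\cD$ is seen to be a core for these operators. Since the Fock representation is irreducible,
\[
\cK=\cF(\gh_\delta)\otimes\cK',
\]
where $\cK'$ reduces $H'_\delta$ and $P'_\delta$.

\medskip
\noindent\textbf{Step 2.} \emph{A trial state in $\cK$.} Let $e_\delta:=\langle\Psi,H'_\delta\Psi\rangle$ and $0<\epsilon\le1$. Since $\Psi\in\cK$, there are a unit vector $\Phi'\in\cK'$ and a point $p'\in\R^d$ such that
\[
H'_\delta\le e_\delta+\epsilon\quad\text{and}\quad|P'_\delta-p'|\le\epsilon
\]
on the spectral support of $\Phi'$. Choose $Q$ and a unit vector $\varphi\in D(H_\delta(Q))$ with $\langle\varphi,H_\delta(Q)\varphi\rangle\le E_\delta+\epsilon$. By \eqref{eq:kick}, the expectation of $H_f$ in $\Phi:=\varphi\otimes\Phi'$ is bounded uniformly in $\delta\le1$ and $\epsilon$. Proposition \ref{prop:passive} and \eqref{eq:split} give
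\[
\lambda\le\langle\Phi,H(Q+p')\Phi\rangle\le E_\delta+e_\delta+C(\epsilon+\eta_\delta).
\]

It remains to identify the limit of $e_\delta$. By \eqref{eq:pull}, Proposition \ref{prop:passive} and the separability of $\cG$,
\[
b(\kappa)\Psi=-h(\kappa)(L_+(P-\xi)+\omega)^{-1}\Psi
\]
for almost all $\kappa$. Hence $\bb\Psi\in\gh_c\otimes\cG$, and \eqref{eq:Hprime} shows that $e_\delta\to\cE_\infty(\Psi)$ as $\delta\to0$. With \eqref{eq:Edelta}, we obtain $\lambda\le E_0+\cE_\infty(\Psi)$.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:main}

\begin{proof}[Proof of Theorem \ref{thm:diss}]
On $\Ran\Pi_E$, the operator
\[
D:=\bb_+^*\bb_+-(H(P)-E_0)
\]
is bounded and self-adjoint. By Proposition \ref{prop:out}, it commutes with $H(P)$. Let $(\lambda,\beta)$ be a point of the joint spectrum of $H(P)$ and $D$. There are unit vectors $\psi_n\in\Ran\Pi_E$ such that
\[
(H(P)-\lambda)\psi_n\to0,\qquad\cE_+(\psi_n)\to\lambda-E_0+\beta .
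\]
Choose $t_n$ so large that \eqref{eq:late} holds. Proposition \ref{prop:limit} provides a unit vector $\Psi$ with $H(P)\Psi=\lambda\Psi$ and $\cE_\infty(\Psi)=\lambda-E_0+\beta$. Since $\lambda\le E<E_0+\Lambda$, Proposition \ref{prop:eig} gives $\beta=0$. Hence $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
Let $E<E_0+\Lambda$, and let $\psi\in\Ran\Pi_E$ belong to the singular subspace of $H(P)$. The operator $\bb_+$ intertwines $H(P)$ with $K$, which is purely absolutely continuous. Hence $\bb_+\psi=0$, and Theorem \ref{thm:diss} gives $H(P)\psi=E_0\psi$. The second statement is Proposition \ref{prop:PF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rest}]
Let $t_n\to\infty$ be arbitrary. We apply Proposition \ref{prop:limit} with $\psi_n=\psi$, so that \eqref{eq:late} is automatic. By Theorem \ref{thm:diss},
\begin{equation}\label{eq:sat}
\langle\Psi,H(P)\Psi\rangle=E_0+\cE_\infty(\Psi).
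\end{equation}

(i) Lemma \ref{lem:lower} with $Q=P+\eta$, together with \eqref{eq:kick} and \eqref{eq:sat}, gives
\[
\eta\cdot\langle\Psi,p\,\Psi\rangle+\tfrac12\eta^2\ge0\qquad\text{for all }\eta\in\R^d .
\]
Hence $\lim_n\langle\psi_{t_n},p\,\psi_{t_n}\rangle=\langle\Psi,p\,\Psi\rangle=0$. The sequence and the ultrafilter are arbitrary, so (i) follows.

(ii) We first remove the energy at infinity. Let $H_{f,\delta}$ be the operator $\dd\Gamma(\omega)\otimes1$ of Lemma \ref{lem:fact} for $\mathfrak k=\one(\omega\ge\delta)\gh$. These operators commute with each other and with $H_f$ and $P_f$. They are bounded above by $H_f$, and they increase as $\delta\downarrow0$. Their limit $H_{f,0}$ satisfies $\|H_{f,0}^{1/2}\Phi\|=\|\bb\Phi\|$ on $D(H_f^{1/2})$.

Replacing $H_f$ by $H_{f,0}$ preserves (R1)--(R3). We work from now on in this new representation. There, by \eqref{eq:sat}, $\Psi$ has energy $E_0$, and so $H(P)\Psi=E_0\Psi$ by Lemma \ref{lem:lower}. Then \eqref{eq:pull} gives $\|b(\kappa)\Psi\|\le|h(\kappa)|/\omega$, which is square integrable because $\mu>-1/2$.

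We use the following fact on regular representations of the canonical commutation relations \cite[Section 4]{DG1}. If $\sum_j\|b(f_j)\Psi\|^2$ is bounded over finite orthonormal families $(f_j)$, then $\Psi$ lies in the closed span of the vectors $W(f)\Phi$, where $\Phi$ is annihilated by all the $b(f)$.

As in Lemma \ref{lem:fact}, this span is of the form $\cF\otimes\cG'$, and the Hamiltonian acts on it as $H(P-P')+H'$, with $H'\ge0$. Decompose it over the joint spectrum of $P'$ and $H'$. By Proposition \ref{prop:PF}, the equation $H(P)\Psi=E_0\Psi$ forces $H(0)$ to have a ground state $\Omega_0$ in Fock space, and
\[
\Psi=\Omega_0\otimes\Psi',\qquad P'\Psi'=P\Psi' .
\]
Therefore $\langle\Psi,e^{iy\cdot p}\Psi\rangle=\langle\Omega_0,e^{-iy\cdot P_f}\Omega_0\rangle$, and Proposition \ref{prop:limit}(i) concludes the proof.
\end{proof}

\appendix

\section{Construction of the limiting representation}\label{app:gns}

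We prove parts (i)--(iii) of Proposition \ref{prop:limit}. Here hats distinguish the new operators from those in Fock space. Let $(\cG_1,\pi,\Psi)$ be the GNS triple of the state
\[
B\mapsto\lim_n\langle\varphi_n,B\varphi_n\rangle
\]
on the bounded operators of $\cF$. Let $R:=(1+H_f+P_f^2)^{-1}$, and let $\cG$ be the closure of $\Ran\pi(R)$. Since $R^{-1}\Pi_E$ is bounded, $\Psi=\pi(\Pi_E)\Psi\in\Ran\pi(R)$.

\emph{Invariance of $\cG$.} The operators $\pi(e^{i(tH_f+y\cdot P_f)})$ commute with $\pi(R)$, so they preserve $\cG$. If $f$ has compact support, then $W(f)=e^{i\phi(f)}$ preserves $D(R^{-1/2})$, and so $\pi(W(f))$ preserves $\cG$. This extends to all $f\in\gh_0$, because
\begin{equation}\label{eq:Wcont}
\|(W(f)-W(f'))R\|\le C(1+\|f\|)\|f-f'\|_0 .
\end{equation}

\emph{Generators.} Let $T$ be $\phi(f)$, $H_f$ or $P_f^j$. Since $T^2R^2$ is bounded, $t\mapsto e^{itT}R^2$ is of class $\mathrm C^1$ in norm. Hence $\pi(e^{itT})$ is strongly continuous on $\cG$, and its generator satisfies $\hat T\pi(R^2)=\pi(TR^2)$. Properties (R1) and (R2) are inherited from $\cF$.

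By Fourier inversion and density, $\pi(F(H_f,P_f))=F(\hat H_f,\hat P_f)$ on $\cG$ for all $F\in\mathrm C_0(\R^{d+1})$. Thus $\hat H_f\ge0$, and $\pi(R)$ restricts to $\hat R:=(1+\hat H_f+\hat P_f^2)^{-1}$. By closure,
\begin{equation}\label{eq:gen}
\hat T\hat R=\pi(TR)\quad\text{on }\cG,\qquad T=\phi(f),\ H_f,\ P_f^j,\ P_f^2 .
\end{equation}
Since $\pi$ preserves positivity, \eqref{eq:fieldbounds} and the inequality in (R3) hold on $\Ran\hat R=\cD$. They extend to $D(\hat H_f^{1/2})$.

\emph{The vector $\Psi$.} Let $T$ be as in \eqref{eq:gen}. For $\Phi\in\cG$,
\[
\langle\hat T\hat R\Phi,\Psi\rangle=\langle\Phi,\pi(RT\Pi_E)\Psi\rangle=\langle\hat R\Phi,\pi(T\Pi_E)\Psi\rangle .
\]
So $\hat T\Psi$ is the orthogonal projection of $\pi(T\Pi_E)\Psi$ onto $\cG$. By linearity, this gives (i) and (iii); the case of $e^{iy\cdot P_f}$ is immediate.

By \eqref{eq:gen}, $\pi(\phi(f)R^{1/2})$ maps the dense subspace $\hat R^{1/2}\cG$ into $\cG$, and hence preserves $\cG$. Also $\pi(R^{-1/2}\Pi_E)\Psi\in\Ran\pi(R^{1/2})\subset\cG$. Therefore $\pi(\phi(f)\Pi_E)\Psi$ already lies in $\cG$, which gives (ii).

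Finally, we replace $\cG$ by the smallest closed subspace that contains $\Psi$ and is invariant under the unitary groups above. It is separable by \eqref{eq:Wcont}.

\section{The bottom of the spectrum}\label{app:PF}

The following argument is a variant of the Perron--Frobenius method of Gross \cite{Gr}.

\begin{prop}\label{prop:PF}
If $E_0$ is an eigenvalue of $H(P)$ in Fock space, then $P=0$ and the eigenvalue is simple.
\end{prop}

\begin{proof}
Choose a lattice $\mathcal L\subset\R^d$ containing $P$. Let $\mathbb T$ be the torus whose characters are the $e^{iQ\cdot z}$, $Q\in\mathcal L$. On $L^2(\mathbb T)\otimes\cF$, consider
\[
\tilde H:=\bigoplus_{Q\in\mathcal L}H(Q)=\tilde H_0+\phi(h),\qquad\tilde H_0:=\tfrac12(-i\nabla_z-P_f)^2+H_f .
\]
The conjugation $f(\xi,k)\mapsto\overline{f(-\xi,k)}$ fixes $h$ and commutes with $e^{-s\omega}$ and $e^{-iy\cdot\xi}$. In the associated Gaussian representation of $\cF$, the vacuum is the function $1$, the field $\phi(h)$ is a multiplication operator, and $e^{-sH_f}$ and $e^{-iy\cdot P_f}$ preserve positivity \cite[Chapter I]{Si}.

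The operator $e^{-s\tilde H_0}$ is the product of $e^{-sH_f}$ and a Gaussian average over $y$ of $e^{iy\cdot(-i\nabla_z-P_f)}$. It therefore preserves positivity. The lowest eigenvalue of $\tilde H_0$ is simple, with eigenfunction $1$, so this semigroup is ergodic. The truncations of $\phi(h)$ are infinitesimally $\tilde H_0$-bounded, uniformly in the truncation. Hence $e^{-s\tilde H}$ also preserves positivity and is ergodic \cite[Theorems XIII.43--XIII.45]{RS}.

By assumption, $E_0=\inf\spec\tilde H$ is an eigenvalue. It is therefore simple, with a strictly positive eigenfunction. The translations of $\mathbb T$ commute with $\tilde H$ and preserve positivity, so they fix this eigenfunction. It thus lies in the fibre $Q=0$.
\end{proof}

\end{document}
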